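# Sources of simple modules in nilpotent blocks are torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every prime, the source of the simple module of a nilpotent block is a torsion element of the Dade group. Hence Puig's finiteness conjecture holds for nilpotent blocks and for their normal sub-blocks. More generally, if the simple modules of a block form one orbit under automorphisms, then they have torsion endo-permutation sources. The proof uses the classification of finite simple groups.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $\ell>0$, and let $\mathcal O$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$.

Puig [P1] proved that a nilpotent block with defect group $P$ has source algebra $\operatorname{End}_{\mathcal O}(V)\otimes\mathcal OP$. Here $k\otimes V$ is an endo-permutation module, and is a source of the simple module of the block. It is determined by its class in the Dade group $D(P)$. This group is finitely generated [P2], but it is infinite unless $P$ is cyclic.

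It is a long-standing conjecture that this class is always torsion; see [S1, Th]. Puig's finiteness conjecture asserts that only finitely many source algebras have a given defect group. For want of a bound on $V$, it has been open even for nilpotent blocks.

### Previous results

To my knowledge, the torsion conjecture was known in the following main cases.

* It holds for $\ell$-solvable groups (Puig; see [Mz, Th]).
* For $\ell\ge5$, it holds for blocks of $H\rtimes P$ that come from a defect zero block of $H$ (Salminen [S1, S2]).
* It holds for Klein four defect groups (Craven–Eaton–Kessar–Linckelmann [CEKL]), and for blocks of maximal defect with dihedral defect groups (Koshitani–Lassueur–Tuvay–Yılmaz [KLTY]).

The introduction of [KLTY] lists the families of groups for which Puig's conjecture is known.

Several recent theorems determine blocks up to weaker equivalences. Jiang–Zhang–Zhou [JZZ] show that blocks with abelian defect groups and one orbit of simple modules are inertial. Zhang–Zhou [ZZ] show that a block with one simple module is Morita equivalent to a block of a solvable group. A proof of Donovan's conjecture is announced in [OA]. These statements do not restrict $V$, since every nilpotent block is already basically Morita equivalent to $\mathcal OP$.

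### New results

Call a block of $kG$ *homogeneous* if its simple modules are all conjugate under $\operatorname{Aut}(G)$. This class of blocks appears in [MNS, JZZ].

**Theorem A.** *Let $X$ be a simple module in a homogeneous block of a finite group $G$. Then $X$ has an endo-permutation source whose class in the Dade group is torsion. The same holds for every extension of $X$ to a finite group containing $G$ as a normal subgroup.*

This proves the torsion conjecture, and extends Salminen's theorem to $\ell=2,3$. It also proves Feit's conjecture (only finitely many sources occur for a given vertex) for blocks with one simple module.

**Corollary B.** *Fix an $\ell$-group $P$. Up to isomorphism, only finitely many interior $P$-algebras over $\mathcal O$ are source algebras of blocks with defect group $P$ of the following kinds:*

1. *nilpotent blocks;*
2. *blocks of normal subgroups covered by a nilpotent block;*
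3. *homogeneous blocks, if $P$ is abelian.*

**Corollary C.** *For odd $\ell$, the source algebras over $k$ of nilpotent blocks with defect group $P$ are exactly the algebras $\operatorname{End}_k(V)\otimes kP$, where $V$ is a self-dual indecomposable endo-permutation module with vertex $P$. For $\ell=2$ and $P$ elementary abelian or dihedral, the only one is $kP$.*

### Method

The starting point is Puig's *Nilpotent extensions of blocks* [P3]. A normal sub-block of a nilpotent block need not be nilpotent, but it inherits the Dade algebra. One should therefore follow the Dade class through a larger class of blocks that is closed under passing to normal subgroups, working with $k^\times$-groups. We do this with homogeneous blocks and characteristic subgroups, and combine it with tensor decomposition as in [Fe]. This reduces Theorem A to simple groups.

For groups of Lie type there are three further ingredients.

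* The sources of a Bonnafé–Rouquier bimodule have order at most $2$, because their classes are governed by a tangent representation (Proposition 4.1).
* An isolated homogeneous block has defect zero (Proposition 6.3).
* The parabolic subgroup defining the bimodule can be chosen stable under the relevant $\ell$-group of automorphisms (Lemma 7.1).

For the groups outside the generic Lie type families we rely on published classifications and tables, quoted as (Q1) in §5.

## 2. A class of modules

A module $V$ for an $\ell$-group has *finite order* if $V\otimes V^*$ and some $V^{\otimes n}$, $n\geq1$, are permutation modules. For an $\ell$-group, monomial modules over $k$ are permutation modules, and so are summands of permutation modules.

For a finite group $G$, let $\mathcal T$ be the class of summands of finite direct sums of modules $\operatorname{Ind}_Q^GV$, where $Q$ is an $\ell$-subgroup and $V$ has finite order.

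**Lemma 2.1.**

(a) *An indecomposable module lies in $\mathcal T$ if and only if it has an endo-permutation source with torsion class.*

(b) *The class $\mathcal T$ is closed under sums, summands, duals, restriction, induction, tensor products and tensor induction. Membership can be tested on a Sylow $\ell$-subgroup, or after inflation.*

*Proof.* Among $\ell$-groups, modules of finite order are closed under summands, duals, restriction, tensor products and tensor induction.

By Mackey's formula, a source of an indecomposable module in $\mathcal T$ is a summand of a restriction of a module of finite order. So it is endo-permutation with torsion class. Conversely, if $n[V]=0$, then $V^{\otimes n}$ is an endo-permutation module with a trivial summand, and hence a permutation module. This proves (a).

A module is a summand of the module induced from its restriction to a Sylow subgroup. With Mackey's formula, this reduces (b) to $\ell$-groups. There, inflation respects vertices and sources. A sum of modules $\operatorname{Ind}V$ is the same thing as a direct sum of subspaces permuted by the group, each of finite order for its stabiliser. The remaining operations preserve this description. ∎

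A *$k^\times$-group* $\hat N$ is a central extension of a finite group $N$ by $k^\times$. We require $k^\times$ to act on modules by scalar multiplication, and to be fixed pointwise by automorphisms. Blocks of $\hat N$ are the blocks of the corresponding twisted group algebra $k_*\hat N$. Every $\ell$-subgroup of $N$ lifts uniquely to $\hat N$, so $\mathcal T$ makes sense for $\hat N$-modules.

An ordinary group $N$ is treated as $k^\times\times N$. The automorphisms of $k^\times\times N$ include the twists by linear characters of $N$.

A simple $\hat N$-module $X$ is *homogeneous* if every simple module in its block is $\operatorname{Aut}(\hat N)$-conjugate to $X$.

Suppose an $\ell$-group $P$ acts on $\hat N$ and fixes the isomorphism class of $X$. Since $H^1(P,k^\times)=H^2(P,k^\times)=0$, there is a unique compatible action of $P$ on $X$. Write $X_P$ for this $kP$-module. Call $X$ *good* if $X_P\in\mathcal T$ for all such $P$.

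It suffices to test goodness on a Sylow $\ell$-subgroup of the stabiliser $\operatorname{Aut}(\hat N)_X$. If $X$ is good, then by uniqueness every extension of $X$ to a $k^\times$-group containing $\hat N$ as a normal subgroup lies in $\mathcal T$. So Theorem A follows from the next statement.

**Theorem 2.2.** *Every homogeneous simple module of a $k^\times$-group is good.*

## 3. Reduction to simple groups

**Proposition 3.1.** *Suppose Theorem 2.2 holds for all $k^\times$-groups over non-abelian simple sections of $N$. Then it holds for $\hat N$.*

*Proof.* We use induction on $|N|$. Let $X$ be homogeneous and $P$-stable, and extend it to $\hat\Gamma=\hat N\rtimes P$.

**Case 1: $N$ has a characteristic subgroup $M$ with $1<M<N$.** Let $Y$ be a simple constituent of $X|_{\hat M}$, with representation $\rho$. Let $I$ be its stabiliser in $\Gamma$, and put $J=I\cap N$. Clifford theory gives
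$$X\cong\operatorname{Ind}_I^\Gamma(Y\otimes W),\qquad W=\operatorname{Hom}_{\hat M}(Y,X).\tag{3.1}$$
Here $Y$ is extended to a $k^\times$-group over $I$, and $W$ is a module for a $k^\times$-group $\widehat{I/M}$. Explicitly, $\widehat{I/M}$ consists of the pairs $(g,u)\in\hat I\times GL(Y)$ with $u\rho(m)u^{-1}=\rho(gmg^{-1})$ for all $m\in\hat M$, modulo the pairs $(m,\rho(m))$. The restriction of $W$ to $\widehat{J/M}$ is simple.

The module $Y$ is homogeneous. Indeed, a simple module in its block lies under some simple module in the block of $X$. That module is ${}^\alpha X$ for an automorphism $\alpha$, and $\alpha$ preserves $\hat M$.

The $\widehat{J/M}$-module $W$ is also homogeneous. The functor $\operatorname{Ind}_J^N(Y\otimes-)$ is exact and fully faithful, and it preserves simplicity. So it sends a simple module $W'$ in the block of $W$ to a simple module in the block of $X$, say ${}^\alpha X$. After changing $\alpha$ by an inner automorphism, we may assume that $\alpha$ fixes $Y$. Choose $v\in GL(Y)$ with $v\rho(m)v^{-1}=\rho(\alpha m)$. Then $(g,u)\mapsto(\alpha g,vuv^{-1})$ is an automorphism of $\widehat{J/M}$ carrying $W$ to $W'$.

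By induction, $Y$ and $W$ are good. Hence $X\in\mathcal T$ by (3.1).

In the remaining cases $N$ is trivial or characteristically simple. If $N$ is an $\ell$-group, then $\dim X=1$ and there is nothing to prove.

**Case 2: $N$ is an elementary abelian $r$-group, $r\ne\ell$.** The $P$-module $X\otimes X^*$ is a summand of the monomial module $k_*\hat N$, so it is a permutation module.

For $X^{\otimes4}$ we use a form of Zarhin's trick. Let $\omega$ be the commutator form on $N$, and let $R$ be its radical. Choose $a,b\in\mathbb F_r$ with $a^2+b^2=-1$. The plane
$$U=\langle(1,0,a,b),(0,1,-b,a)\rangle\subset\mathbb F_r^4$$
equals its orthogonal complement for the dot product. So the subgroup $A=(N\otimes U)+R^4$ of $N^4=N\otimes\mathbb F_r^4$ is $P$-stable and equals its orthogonal complement for $\omega^{\oplus4}$.

By Clifford theory, the outer tensor product of four copies of $X$ is the direct sum of one-dimensional weight spaces of the abelian group $\hat A$. These are permuted by $P$. So $X_P^{\otimes4}$ is a permutation module, and $X_P$ has finite order.

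**Case 3: $N=S_1\times\dots\times S_t$ with $S_i$ non-abelian simple.** The groups $\hat S_i$ commute with one another, so $k_*\hat N=\bigotimes k_*\hat S_i$ and $X=\bigotimes X_i$.

Replace one $X_i$ by a simple module $X_i'$ in the same block. The result is conjugate to $X$, so the multiset of isomorphism classes of pairs $(\hat S_j,X_j)$ is unchanged. Hence $(\hat S_i,X_i')\cong(\hat S_i,X_i)$. Thus each $X_i$ is homogeneous, and so good by hypothesis.

By uniqueness, $X_P$ is a tensor product of modules tensor induced from the $(X_i)_{N_P(S_i)}$, one for each $P$-orbit of factors. So $X_P\in\mathcal T$. ∎

## 4. A geometric criterion for torsion

Varieties are over $\overline{\mathbb F}_p$ with $p\ne\ell$. Cohomology is étale cohomology with coefficients in $k$, obtained by extending scalars from a finite field.

**Proposition 4.1.** *Let a finite group $\Delta$ act on a smooth quasi-affine variety $\mathbf Y$. Suppose that for every $\ell$-subgroup $R$, the variety $\mathbf Y^R$ is empty or of pure dimension $d(R)$. Let $e\in Z(k\Delta)$ be an idempotent such that $eH_c^*(\mathbf Y)\to eH^*(\mathbf Y)$ is bijective, and put $M=eH_c^*(\mathbf Y)$. Then:*

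(a) *every vertex of an indecomposable summand of $M$ fixes a point of $\mathbf Y$;*

(b) *if an $\ell$-subgroup $R$ fixes a point, then $M\otimes M^*$ and $M\otimes M$ are permutation $kR$-modules.*

*Proof.* Write $e_R=\operatorname{Br}_R(e)$. For a variety $\mathbf Z$, let $K(\mathbf Z)$ be the cone of $R\Gamma_c(\mathbf Z)\to R\Gamma(\mathbf Z)$.

**Step 1: $e_RK(\mathbf Y^R)$ is acyclic for every $\ell$-subgroup $R$.** This is a Smith theory argument. The case $R=1$ is the hypothesis. Otherwise choose $Q\lhd R$ of index $\ell$, and assume the claim for $Q$. Put $\bar R=R/Q$, and let $j$ be the inclusion of $\mathbf Y^Q\setminus\mathbf Y^R$ in $\mathbf Y^Q$.

The direct image of $j_!k$ on $\mathbf Y^Q/\bar R$ is a constructible sheaf whose stalks are free $k\bar R$-modules. So $R\Gamma_c(\mathbf Y^Q,j_!k)$ and $R\Gamma(\mathbf Y^Q,j_!k)$ are perfect over $k\bar R$. Therefore restriction $K(\mathbf Y^Q)\to K(\mathbf Y^R)$ is an isomorphism in the stable category $D^b(k\bar R)/\mathrm{perf}$. It commutes with $kC_\Delta(R)$.

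We have $e_Q-e_R=\operatorname{Tr}_Q^R(a)$ for some $a\in kC_\Delta(Q)$, and such a trace acts as zero in the stable category. By induction $e_Q$ also acts as zero on $K(\mathbf Y^Q)$. Hence $e_RK(\mathbf Y^R)$ is perfect over $k\bar R$. But $\bar R$ acts trivially on this complex, so it is a sum of shifts of trivial modules. Being perfect, it is acyclic.

**Step 2: $e_RH_c^i(\mathbf Y^R)=0$ for $i\ne d(R)$.** The variety $\mathbf Z=\mathbf Y^R$ is smooth and quasi-affine. Choose a dense open immersion $j:\mathbf Z\to\mathbf Z'$ with $\mathbf Z'$ affine. The map $H_c^i(\mathbf Z)\to H^i(\mathbf Z)$ factors through $H^i(\mathbf Z',j_!k)$, which vanishes for $i>d(R)$ by Artin's theorem. By Poincaré duality the map is also zero for $i<d(R)$. Now apply Step 1.

**Step 3: conclusion.** We use two known facts.

* By Rickard [Ri] (see [BDR, §2]), $R\Gamma_c(\mathbf Y)$ is represented by a bounded complex of $\ell$-permutation modules whose Brauer construction at $R$ represents $R\Gamma_c(\mathbf Y^R)$.
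* A map of $\ell$-permutation modules splits if all its Brauer constructions are injective, or if all are surjective [Bc]. So a bounded complex of such modules whose Brauer constructions have cohomology only in degree $0$ is homotopy equivalent to its $H^0$, and this $H^0$ is an $\ell$-permutation module.

Let $C$ be $e$ times Rickard's complex. By Step 2, its Brauer construction $C(R)$ has cohomology only in degree $d(R)$, and has none if $\mathbf Y^R=\emptyset$.

Apply the second fact to $C\otimes C^*$. It shows that $\operatorname{End}_k(M)$ is an $\ell$-permutation module, and that its Brauer construction at $R$ is zero when $\mathbf Y^R=\emptyset$. This Brauer construction is non-zero at a vertex of any summand of $M$. This proves (a) and the first half of (b).

Now let $R$ fix a point $y$. As $p\nmid|R|$, the tangent representation $T_y\mathbf Y$ lifts to a complex representation $E$ of $R$, and $\dim E^Q=d(Q)$ for all $Q\le R$. Let $C'$ be the reduced cellular chain complex of the representation sphere $S^E$, for an $R$-CW structure. Then $C'(Q)$ has one-dimensional cohomology, lying in cohomological degree $-2d(Q)$.

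So the second fact applies to $C\otimes C\otimes C'$. Its $H^0$ is $M\otimes M$, since $R$ acts trivially on any one-dimensional module. ∎

The last step is inspired by the relation between representation spheres and the Dade group in [BY].

## 5. Simple groups: first cases

By Proposition 3.1, it suffices to prove Theorem 2.2 for a $k^\times$-group $\hat S$ over a non-abelian simple group $S$, **assuming it for all smaller simple groups**. We keep this assumption until the end of §7.

Let $X$ be a homogeneous $\hat S$-module. The group $K=[\hat S,\hat S]$ is finite and quasi-simple, with cyclic centre of order prime to $\ell$. The group $\operatorname{Aut}(\hat S)\le\operatorname{Aut}(S)$ consists of the automorphisms of $K$ that centralise $Z(K)$. Let $P$ be a Sylow $\ell$-subgroup of $\operatorname{Aut}(\hat S)_X$.

Call $K$ *generic* if it is a central quotient of a quasi-simple group $\mathbf G^F$, where $\mathbf G$ is simple and simply connected in characteristic $p$, and $F$ is a Steinberg endomorphism. Otherwise $S$ is alternating, sporadic or the Tits group, or $K$ is an exceptional cover. We quote two facts.

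**(Q1)** *If $K$ is not generic, then the block of $X$ has cyclic defect groups, of order at most $2$ if $\ell=2$.*

The homogeneous blocks of these groups are treated in [MNS, Proposition 2.6, Theorem 2.8, Proposition 2.11]. For alternating groups and their double covers, homogeneity forces weight at most $1$. For the finitely many other groups, the defects are read from the ordinary character tables [At]; see also [AE, La]. Ordinary tables suffice, because a block is homogeneous exactly when the orbit sums of its ordinary characters are proportional on $\ell$-regular classes.

**(Q2)** [MNS, Proposition 3.1] *If $K$ is generic and $p=\ell$, then the block of $X$ has central defect. So $X$ is the Steinberg module.*

### Non-generic groups

For these groups $|\operatorname{Aut}(\hat S):S|_\ell$ is $1$ if $\ell$ is odd, and at most $2$ if $\ell=2$ [At]. This uses that the automorphisms centralise $Z(K)$.

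Suppose $P\le S$. We may assume that the block has positive defect. Some edge of its Brauer tree ends in a non-exceptional leaf. The corresponding simple module has an endo-permutation source [Li, Chapter 11], and by homogeneity so does $X$. The Dade group of a cyclic group is finite, so $X_P\in\mathcal T$.

Otherwise $\ell=2$, and $X_P$ is the restriction of an extension of $X$ to a group $K.2$. By (Q1), the block of this extension has one simple module and a defect group of order at most $4$. If that group is cyclic, then the block is nilpotent and the Dade group is finite. If it is a Klein four group, then the source is trivial by [CEKL]. In both cases $X$ is good.

### Defining characteristic

By (Q2), $X$ is the top reduced homology of the building. The group $P$ normalises a Sylow $p$-subgroup of $S$, so it fixes a chamber. By the Solomon–Tits theorem, the apartments containing that chamber give a basis of $X$, which $P$ permutes up to sign. So $X_P$ is a permutation module.

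### Notation for the remaining case

From now on $K$ is generic and $p\ne\ell$. Inflate $X$ to $\mathbf G^F$. Its block $b$ is homogeneous. By Broué–Michel, $b$ lies in $\mathcal E_\ell(\mathbf G^F,s)$ for a semisimple $\ell'$-element $s$ of the dual group. The element $s$ is *isolated* if $C^\circ_{\mathbf G^*}(s)$ lies in no proper Levi subgroup.

Let $\mathbf T_0$ be the standard maximal torus of $\mathbf G$, and put $\tilde{\mathbf G}=(\mathbf G\times\mathbf T_0)/Z(\mathbf G)$. This group has connected centre, and the standard field and graph endomorphisms extend to it. We use standard Deligne–Lusztig theory as in [CE, GM].

## 6. The isolated case

For an irreducible character $E$ of a Weyl group, let $a(E)$ be Lusztig's $a$-invariant.

**Lemma 6.1.** *Let $W_I$ be a proper parabolic subgroup of a finite Weyl group $W$. Let $E'\in\operatorname{Irr}(W_I)$, and let $E$ be a constituent of $\operatorname{Ind}E'$. Then $a(E)\ne a(E')$ or $a(E\otimes\mathrm{sgn})\ne a(E'\otimes\mathrm{sgn})$.*

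*Proof.* We use the following properties of cells [Lu1, Chapter 5; Lu2, Chapters 14–15]. Let $w_0$ and $w_I$ be the longest elements of $W$ and $W_I$.

* Each $E$ belongs to a two-sided cell $c(E)$ on which the $a$-function equals $a(E)$, and $c(E\otimes\mathrm{sgn})=w_0c(E)$.
* The $a$-function of $W$ restricts to that of $W_I$.
* If $y\le_Lx$ and $a(y)=a(x)$, then $y\sim_Lx$.

Let $x$ lie in a left cell of $W_I$ whose module contains $E'$. The induced module is filtered by modules of left cells consisting of elements $y\le_Lx$ [Ge2]. So $a(E)=a(E')$ implies $x\in c(E)$, and hence $c(E')\subset c(E)$. In the same way, the second equality implies $w_Ic(E')\subset w_0c(E)$.

If both equalities hold, then $x$ and $y=w_0w_Ix$ lie in $c(E)$. Lengths add in the product $(w_0w_I)x$, so $y\le_Lx$. Thus $y\sim_Lx$, and $x$ and $y$ have the same right descent set. But the descent set of $x$ lies in $I$, while that of $y$ contains every simple reflection outside $I$. This is a contradiction. ∎

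Let $\nu$ be the number of positive roots of $\mathbf G$. The *degree polynomial* of a class function $f$ on $\mathbf G^F$ is
$$\delta_f(x)=\sum_{\mathbf T}\frac{\varepsilon_{\mathbf G}\varepsilon_{\mathbf T}}{|W(\mathbf T)^F|}\cdot\frac{|\mathbf G|(x)}{x^\nu\,|\mathbf T|(x)}\cdot({}^*R_{\mathbf T}^{\mathbf G}f)(1).$$
The sum is over classes of $F$-stable maximal tori, and $|\cdot|(x)$ denotes the order polynomial; compare [GM, §2.3].

The polynomial $\delta_f$ is linear in $f$, and depends only on the values of $f$ on unipotent elements. It is invariant under automorphisms and satisfies $\delta_f(q)=f(1)$. The same definition applies to $\tilde{\mathbf G}^F$, and restriction to $\mathbf G^F$ does not change $\delta_f$.

If $\delta_f\neq0$, call the pair (valuation, degree) of $\delta_f$ the *type* of $f$. Unipotent elements are $\ell$-regular, so homogeneity gives the following.

**(6.1)** *All irreducible Brauer characters in $b$ and in its conjugates under automorphisms have the same degree polynomial. Hence all virtual characters of non-zero degree that agree on $\ell$-regular elements with a combination of them have the same type.*

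We also need the following facts from Lusztig's classification [Lu1, 4.23, 4.26; GM, §§3.3, 4.2]. Let $\tilde s\in\tilde{\mathbf G}^{*F}$ be semisimple, and let $W_{\tilde s}$ be the Weyl group of its centraliser.

* The series $\mathcal E(\tilde{\mathbf G}^F,\tilde s)$ is partitioned into families, indexed by the $F$-stable two-sided cells of $W_{\tilde s}$. The characters in the family of $c(E)$ have type $(a(E),\,\nu-a(E\otimes\mathrm{sgn}))$.
* The uniform functions in the span of the series have a basis of almost characters $R_E$, and $R_E$ involves only the family of $c(E)$. So the uniform projection $\pi$ respects the decomposition of class functions according to the types of their constituents.
* The projection $\pi$ commutes with Lusztig induction. Lusztig induction sends $R_{E'}$ to a combination of those $R_E$ for which $E$ occurs in $\operatorname{Ind}E'$.
* Lusztig induction from $\mathbf L$ multiplies degree polynomials by a polynomial of valuation $0$ and degree $\nu-\nu_{\mathbf L}$.

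**Lemma 6.2.** *Let $\tilde s$ be isolated, and let $\tilde{\mathbf L}$ be a proper $F$-stable Levi subgroup with $\tilde s\in\tilde{\mathbf L}^*$. Let $\lambda\in\mathcal E(\tilde{\mathbf L}^F,\tilde s)$ and $f=R_{\tilde{\mathbf L}}^{\tilde{\mathbf G}}\lambda$. Let $f_0$ be the part of $f$ made up of the irreducible characters that have the same type as $f$. Then $\pi f_0=0$. In particular $f_0(1)=0$.*

*Proof.* Since $\tilde s$ is isolated, the Weyl group of $C_{\tilde{\mathbf L}^*}(\tilde s)$ is a proper parabolic subgroup of $W_{\tilde s}$. The function $\pi\lambda$ is a combination of $R_{E'}$ with all $E'$ in one two-sided cell. So $f$ has type $(a(E'),\,\nu-a(E'\otimes\mathrm{sgn}))$.

The function $\pi f$ is a combination of $R_E$ with $E$ occurring in some $\operatorname{Ind}E'$. By Lemma 6.1, none of these involves a character of the type of $f$. ∎

**Proposition 6.3.** *If $s$ is isolated, then $b$ has defect zero.*

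*Proof.* **Suppose first that $F$ is a Frobenius endomorphism.** By Kessar–Malle [KM, Theorem A], $b$ contains all constituents of $R_{\mathbf L}^{\mathbf G}\lambda$ for some $F$-stable Levi subgroup $\mathbf L$ and some $\lambda\in\mathcal E(\mathbf L^F,s)$. Moreover, $\lambda$ can be chosen so that its Jordan correspondents in $C^\circ_{\mathbf L^*}(s)^F$ have quasi-central $\ell$-defect. This means that they have central defect on the fixed points of the derived group.

Assume $\mathbf L\ne\mathbf G$. Choose $\tilde\lambda\in\operatorname{Irr}(\tilde{\mathbf L}^F)$ above $\lambda$, and put $f=R_{\tilde{\mathbf L}}^{\tilde{\mathbf G}}\tilde\lambda$. The restriction of $f$ to $\mathbf G^F$ is a sum of conjugates of $R_{\mathbf L}^{\mathbf G}\lambda$. By (6.1), all its constituents have the type of $f$. Restriction preserves types, so $f$ and $f_0$ have the same restriction. Hence $f_0(1)=f(1)\ne0$, contrary to Lemma 6.2.

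So $\mathbf L=\mathbf G$. As $\mathbf G^*$ is adjoint and $s$ is isolated, $C^\circ_{\mathbf G^*}(s)$ is semisimple with centre $\langle s\rangle$ (see [Bo]). This centre is an $\ell'$-group, so the Jordan correspondents of $\lambda$ have defect zero. The component group of $C_{\mathbf G^*}(s)$ is also an $\ell'$-group. The degree formula now shows that $\lambda$ has defect zero.

**Now let $\mathbf G^F$ be a Suzuki or Ree group.** The centre of $\mathbf G$ is trivial, so Lemma 6.2 applies to $\mathbf G$ itself.

If $\ell$ is bad, then $(\mathbf G^F,\ell)$ is $({}^2G_2,2)$ or $({}^2F_4,3)$, and $s=1$. In these cases every unipotent block is principal or of defect zero [Wa, Ma]. The principal block is not homogeneous, since $\mathbf G^F$ is not $\ell$-nilpotent.

Let $\ell$ be good, and suppose that $b$ has positive defect. Choose $\chi\in\operatorname{Irr}(b)\cap\mathcal E(\mathbf G^F,s)$. It is non-zero on some non-trivial $\ell$-element. Since $\chi$ and $\pi\chi$ agree on semisimple elements, there is a pair $(\mathbf T,\theta)$ with $\langle\chi,R_{\mathbf T}^{\mathbf G}\theta\rangle\ne0$ and $\ell\mid|\mathbf T^F|$.

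Let $\eta\ne1$ be a character of $\mathbf T^F$ of $\ell$-power order, dual to $t$. Let $\chi^\circ$ equal $\chi$ on $\ell$-regular elements and $0$ elsewhere. Then $\chi^\circ$ is a combination of characters of $b$, and
$$\langle\chi^\circ,R_{\mathbf T}^{\mathbf G}(\theta\eta)\rangle=|\mathbf T^F|_\ell^{-1}\langle\chi,R_{\mathbf T}^{\mathbf G}\theta\rangle\ne0 .$$
So $b$ contains a character of $\mathcal E(\mathbf G^F,st)$.

As $\ell$ is good, $\mathbf L^*=C_{\mathbf G^*}(t)$ is a proper Levi subgroup. The character just found is therefore $\pm R_{\mathbf L}^{\mathbf G}(\hat t\lambda)$ with $\lambda\in\mathcal E(\mathbf L^F,s)$. On $\ell$-regular elements it agrees with $\pm f$, where $f=R_{\mathbf L}^{\mathbf G}\lambda$.

Thus $f-bf$ vanishes on $\ell$-regular elements. It lies in the span of $\mathcal E(\mathbf G^F,s)$, and the displayed equality holds for every function in that span, for all pairs $(\mathbf T,\theta)$ in the series and also for $\eta=1$. Hence $\pi(f-bf)=0$. By (6.1), the constituents of $bf$ have the type of $f$. So $\pi f_0=\pi f\ne0$, contrary to Lemma 6.2. ∎

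**Proposition 6.4.** *If $s$ is isolated, then $X$ is good.*

*Proof.* By Proposition 6.3, $X$ is projective and $\ell\nmid|Z(\mathbf G^F)|$. The algebra $\operatorname{End}_k(X)$ is a $P$-stable summand of $k\mathbf G^F$, so $X_P$ is an endo-permutation module.

Let $R$ be a vertex of an indecomposable summand of $X_P$, and let $V$ be a source. Then $[V]=[X_R]$ in $D(R)$, and we must show that this class is torsion. The module $V$ has dimension prime to $\ell$ and is projective over $R\cap S$. So $R$ embeds in $\operatorname{Out}(S)$. We may assume that $R$ is not cyclic.

The group of outer diagonal automorphisms has order prime to $\ell$. So $\mathbf G^F$ is untwisted and has a graph automorphism of order $\ell$. Type $D_n$ with $\ell=2$ is excluded, as the centre then has even order. There remain $A_n$ and $E_6$ with $\ell=2$, and $D_4$ with $\ell=3$. In each case $R$ is abelian.

Suppose that $\mathbf G$ has type $A_n$, or that $s\ne1$. Then $C^\circ_{\mathbf G^*}(s)$ has type $A_n$ or $A_2^3$ with $\ell=2$, or type $A_1^4$ with $\ell=3$. None of these groups has a unipotent character of defect zero:

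* For a factor $A_n^\epsilon(q')$ with $q'$ odd, the $p'$-part of the order divided by a unipotent degree is $\prod_h(q'^h-\epsilon^h)/(q'-\epsilon)$. The product is over $n+1\ge2$ hook lengths, so this number is even.
* For a factor $A_1(q')$ with $3\nmid q'$, the unipotent degrees are $1$ and $q'$, while $3\mid q'^2-1$.

Hence $X$ is the reduction of a unipotent character of $D_4(q)$, or of $E_6(q)$ with $\ell=2$. These characters are rational, except for two cuspidal characters of $E_6(q)$ with character field $\mathbb Q(\sqrt{-3})$ [Ge1].

In the rational case $X^*\cong X$. In the other case $X^*$ is the Frobenius twist of $X$, since squaring interchanges the primitive cube roots of unity. By uniqueness, the same isomorphisms hold for $X_R$.

As $R$ is abelian, $D(R)$ is generated by inflated Heller translates of trivial modules [Da]. These are defined over $\mathbb F_\ell$, so the Frobenius twist acts trivially on $D(R)$. In both cases, therefore, $-[V]=[V]$. ∎

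## 7. The non-isolated case

**Lemma 7.1.** *Let $\Psi$ be a reduced root system contained in a lattice $\Lambda$, and let $\theta:\Lambda\to\mathbb Q/\mathbb Z$ be a homomorphism of order prime to $\ell$. Put $\Psi_\theta=\Psi\cap\ker\theta$, and let $U\subset\operatorname{Hom}(\Lambda,\mathbb Q)$ be the annihilator of $\Psi_\theta$. Let a finite group $N$ act on $\Lambda$, preserving $\Psi$ and $\theta$, and suppose that it acts on $U$ through an $\ell$-group. Then there is $u\in U^N$ with*
$$\Psi\cap\ker u=\Psi\cap\mathbb Q\Psi_\theta .$$

*Proof.* Choose $u\in U^N$ generic, so that $\Psi'=\Psi\cap\ker u$ is annihilated by all of $U^N$. Then $\Psi'$ is an $N$-stable root system containing $\Psi_\theta$.

Let $\Psi_i$ be its irreducible components, with stabilisers $N_i$. Let $U_i\subset\operatorname{Hom}(\mathbb Z\Psi_i,\mathbb Q)$ be the annihilator of $\Psi_i\cap\Psi_\theta$. We must show that $U_i=0$.

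Restriction $U\to\bigoplus U_i$ is surjective and kills $U^N$. By Maschke's theorem $(\bigoplus U_i)^N=0$, so $U_i^{N_i}=0$.

Lift $\theta|_{\mathbb Z\Psi_i}$ to $x\in\operatorname{Hom}(\mathbb Z\Psi_i,\mathbb Z_{(\ell)})$. The hyperplanes $\alpha=n$, for $\alpha\in\Psi_i$ and $n\in\mathbb Z$, cut $\operatorname{Hom}(\mathbb Z\Psi_i,\mathbb R)$ into simplices. Let $\sigma$ be the open simplex containing $x$. Its affine span is $x+\mathbb RU_i$.

For $g\in N_i$, the map $v\mapsto x+g(v-x)$ preserves the arrangement, because $x-gx$ is integral on $\Psi_i$. So $N_i$ acts on $\sigma$ through an $\ell$-group, and $x$ is its only fixed point in the affine span. Consequently $N_i$ is transitive on the vertices of $\sigma$, their number $m$ is a power of $\ell$, and $x$ is their barycentre.

Choose an alcove whose closure contains $\sigma$. Its barycentric coordinates are the functions $c_ja_j$, where the $a_j$ are its simple affine roots and the $c_j$ are positive integers. So $1/m=c_ja_j(x)\in\mathbb Z_{(\ell)}$ for some $j$. Hence $m=1$ and $U_i=0$. ∎

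**Proposition 7.2.** *If $s$ is not isolated, then $X$ is good.*

*Proof.* **Step 1: making all automorphisms algebraic.** We use restriction of scalars, following [Di, Ru]. Write $F=\gamma F_0^m$, where $\gamma$ is a graph automorphism. Here $F_0$ is the exceptional isogeny if $\mathbf G$ has one, and the standard $p$-Frobenius otherwise. Put
$$\mathbf H=\tilde{\mathbf G}^m,\qquad\tau(g_1,\dots,g_m)=(g_2,\dots,g_m,\gamma g_1),\qquad F'=\tau F_0 .$$

The first projection identifies $H=\mathbf H^{F'}$ with $\tilde{\mathbf G}^F$, and $G=[\mathbf H,\mathbf H]^{F'}$ with $\mathbf G^F$. It matches Deligne–Lusztig characters and Lusztig series, and isolated series correspond to isolated series.

Let $A$ be generated by $\tau$ and the graph automorphisms that commute with $\gamma$. It is a finite group of algebraic automorphisms of $\mathbf H$ commuting with $F'$. Since $\tau$ acts on $H$ as $F_0^{-1}$, the group $H\rtimes A$ induces all of $\operatorname{Aut}(S)$. So we may replace $P$ by a Sylow $\ell$-subgroup of the stabiliser of $X$ in $H\rtimes A$. Put $\Gamma=HP=H\rtimes A_1$, where $A_1\le A$ is an $\ell$-group.

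**Step 2: passing to $H$.** The simple $kH$-modules above $X$ form one orbit under the $\ell'$-group $\operatorname{Hom}(H/G,k^\times)$. So $P$ fixes one of them, say $\tilde X$, and $\tilde X$ extends uniquely to $\Gamma$.

It suffices to show that this extension lies in $\mathcal T$. Indeed, as in (3.1), its $X$-isotypic component is $X\otimes W$, where $W$ is simple for a $k^\times$-group over an abelian group. Such a module is alone in its block and has dimension prime to $\ell$. It is good by Proposition 3.1. Since $X_P$ is a summand of $(X_P\otimes W)\otimes W^*$, it then lies in $\mathcal T$.

We also record a consequence of the homogeneity of $b$.

**(7.1)** *Every simple module in the block of $\tilde X$ has the form $\lambda\otimes{}^\alpha\tilde X$, with $\alpha\in H\rtimes A$ and $\lambda\in\operatorname{Hom}(H/G,k^\times)$.*

**Step 3: a stable parabolic subgroup.** Let $\tilde s\in\mathbf H^{*F'}$ be the semisimple $\ell'$-element attached to $\tilde X$. It is not isolated, and its centraliser is connected.

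Let $(\mathbf T,\theta)$ be a pair in the series of $\tilde s$. View $\theta$ as a character of the cocharacter lattice of $\mathbf T$, and let $\Psi$ be the set of coroots. Then $\Psi_\theta$ is the root system of $C_{\mathbf H^*}(\tilde s)$.

Call the pair *split* if $F'$ preserves the cone spanned by some positive system of $\Psi_\theta$. Split pairs correspond to maximally split tori of $C_{\mathbf H^*}(\tilde s)$, so they form a single $H$-class in the series. Splitness is preserved by $H\rtimes A$ and by twisting with characters of $H/G$.

Fix a split pair $(\mathbf T,\theta)$, and let $N$ be its stabiliser in $\Gamma$. Then $\Gamma=HN$. Let $\mathbf L\supset\mathbf T$ be the Levi subgroup with coroots $\Psi\cap\mathbb Q\Psi_\theta$, and put $L=\mathbf L^{F'}$. The subgroup $\mathbf L$ is proper and stable under $F'$ and $N$, and $\mathbf L^*\supset C_{\mathbf H^*}(\tilde s)$.

As $Z(\mathbf H)$ is connected, the stabiliser of $\theta$ in the Weyl group is generated by the reflections in $\Psi_\theta$. So $N\cap H\le L$, and $N\cap H$ acts trivially on the annihilator of $\Psi_\theta$. Lemma 7.1 therefore applies. The coroots on which $u\ge0$ define an $N$-stable parabolic subgroup $\mathbf L\mathbf V$, with unipotent radical $\mathbf V$.

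**Step 4: the module for $L$.** Consider the Deligne–Lusztig variety
$$\mathbf Y=\{g\mathbf V\in\mathbf H/\mathbf V: g^{-1}F'(g)\in\mathbf V\,F'(\mathbf V)\}.$$
Let $e_H\in Z(kH)$ and $e_L\in Z(kL)$ be the idempotents attached to $\tilde s$, and put $M=H_c^*(\mathbf Y)e_L$. We quote the following results.

* The map $H_c^*(\mathbf Y)e_L\to H^*(\mathbf Y)e_L$ is bijective, and $M$ induces a Morita equivalence between $kLe_L$ and $kHe_H$ (Bonnafé–Rouquier [BR, §11]; see also [CE, Chapters 10–12]). On Brauer characters this equivalence is $\pm R_{\mathbf L}^{\mathbf H}$.
* The bimodule $M$ does not depend on the parabolic subgroup (Bonnafé–Dat–Rouquier [BDR, Theorem 1.3]).

Write $\tilde X=M\otimes_{kL}Z$ with $Z$ simple. We claim that $Z$ is homogeneous for $k^\times\times L$.

Let $Z'$ be simple in the block of $Z$. By (7.1), $M\otimes_{kL}Z'\cong\lambda\otimes{}^\alpha\tilde X$. So $({}^\alpha\mathbf T,\lambda\cdot{}^\alpha\theta)$ is a split pair in the series of $\tilde s$. After changing $\alpha$ by an element of $H$, we may assume that it equals $(\mathbf T,\theta)$. Then $\alpha$ normalises $\mathbf L$, and $\lambda\otimes{}^\alpha Z$ is a $kLe_L$-module.

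Lusztig induction is compatible with automorphisms and with twisting by $\lambda$. Together with independence of the parabolic subgroup, this gives
$$M\otimes_{kL}(\lambda\otimes{}^\alpha Z)\cong\lambda\otimes{}^\alpha\tilde X .$$
Hence $Z'\cong\lambda\otimes{}^\alpha Z$, which proves the claim.

Every non-abelian simple section of $L$ is a section of the proper subgroup $L\cap G$ of $G$, so it is smaller than $S$. By Proposition 3.1 and our inductive assumption, $Z$ is good.

**Step 5: conclusion.** The group
$$\Delta=\{(g,n)\in\Gamma\times LN: gH=nH\}$$
acts on $\mathbf Y$ by $x\mathbf V\mapsto gxn^{-1}\mathbf V$, computed in $\mathbf H\rtimes A_1$. The normal subgroup $1\times L$ acts freely, and $\Delta/(1\times L)\cong\Gamma$. As $N$ fixes $e_L$, the module $M$ is cut out by a central idempotent of $k\Delta$.

We check the other hypotheses of Proposition 4.1. The variety $\mathbf Y$ is smooth, and it is quasi-affine because $\mathbf H/\mathbf V$ is. For the fixed points, apply [BDR, §3.A] to the reductive group $\mathbf H\rtimes A_1$. An $\ell$-subgroup that has a fixed point is conjugate to the diagonal copy of some $Q\le LN$, and the fixed variety of the latter is a Deligne–Lusztig variety of the centraliser of $Q$. Such a variety has pure dimension. So does its open and closed part that corresponds to $\mathbf Y$.

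Since $M$ is a $\Delta$-module and $\tilde X$ is $\Gamma$-stable, $Z$ is $LN$-stable. It extends to $LN$, because $LN/L$ is an $\ell$-group. The extension lies in $\mathcal T$ by Step 4. Inflate it to $\Delta$. The module of coinvariants $(M\otimes Z)_{1\times L}$ is then a $\Gamma$-module extending $\tilde X$.

By Proposition 4.1, $M$ is a summand of a sum of modules $\operatorname{Ind}_R^\Delta(M|_R)$, where $R$ fixes a point of $\mathbf Y$ and $M|_R$ has finite order. Such an $R$ meets $1\times L$ trivially, so it embeds in $\Gamma$. Therefore
$$\bigl(\operatorname{Ind}_R^\Delta(M|_R)\otimes Z\bigr)_{1\times L}\cong\operatorname{Ind}_R^\Gamma(M|_R\otimes Z|_R)\in\mathcal T .$$
So the extension of $\tilde X$ lies in $\mathcal T$, as required in Step 2. ∎

Sections 5–7 cover all simple groups. This completes the proof of Theorem 2.2, and hence of Theorem A.

## 8. Proofs of the corollaries

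*Proof of Corollary B.* All three kinds of block are homogeneous. In case 2 this is because every simple module of the block lies under the unique simple module of the nilpotent block.

All three are also inertial, by [P1], [P3, Theorem 3.13] and [JZZ, Theorem 1.1] respectively. By [P3, 2.16], the source algebra is
$$\operatorname{End}_{\mathcal O}(V)\otimes_{\mathcal O}\mathcal O_*(P\rtimes\hat E).$$
Here $\hat E$ is a $k^\times$-group over an $\ell'$-subgroup $E$ of $\operatorname{Aut}(P)$, and $V$ is an indecomposable endo-permutation lattice with vertex $P$ and determinant $1$.

A simple module of this algebra restricts to $P$ as a multiple of $k\otimes V$. So $k\otimes V$ is a source of a simple module of the block. By Theorem A, its class lies in the torsion subgroup of $D(P)$, which is finite [P2]. The lattice $V$ is determined by its reduction and its determinant (see [Th]). Finally, there are only finitely many possibilities for $E$, and each $H^2(E,k^\times)$ is finite. ∎

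*Proof of Corollary C.* For odd $\ell$, the torsion classes in $D(P)$ are exactly the self-dual ones, and they are generated by classes tensor induced from cyclic sections [CT]. Mazza [Mz] realises each of them as the source of a simple module of an $\ell$-nilpotent group, and all blocks of such a group are nilpotent. Theorem A excludes every other class.

For elementary abelian and dihedral $2$-groups, $D(P)$ is torsion-free [Da, Th]. So Theorem A gives $V=k$. ∎

## References

[AE] J. An, C. W. Eaton, *Nilpotent blocks of quasisimple groups for odd primes*, J. Reine Angew. Math. 656 (2011); *Nilpotent blocks of quasisimple groups for the prime two*, Algebr. Represent. Theory 16 (2013).

[At] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, *Atlas of Finite Groups*, Oxford, 1985.

[Bc] S. Bouc, *Résolutions de foncteurs de Mackey*, Proc. Sympos. Pure Math. 63 (1998).

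[BDR] C. Bonnafé, J.-F. Dat, R. Rouquier, *Derived categories and Deligne–Lusztig varieties II*, Ann. of Math. 185 (2017).

[Bo] C. Bonnafé, *Quasi-isolated elements in reductive groups*, Comm. Algebra 33 (2005).

[BR] C. Bonnafé, R. Rouquier, *Catégories dérivées et variétés de Deligne–Lusztig*, Publ. Math. IHÉS 97 (2003).

[BY] S. Bouc, E. Yalçın, *Borel–Smith functions and the Dade group*, J. Algebra 311 (2007).

[CE] M. Cabanes, M. Enguehard, *Representation Theory of Finite Reductive Groups*, Cambridge, 2004.

[CEKL] D. Craven, C. W. Eaton, R. Kessar, M. Linckelmann, *The structure of blocks with a Klein four defect group*, Math. Z. 268 (2011).

[CT] J. F. Carlson, J. Thévenaz, *The classification of torsion endo-trivial modules*, Ann. of Math. 162 (2005).

[Da] E. C. Dade, *Endo-permutation modules over $p$-groups I, II*, Ann. of Math. 107, 108 (1978).

[Di] F. Digne, *Descente de Shintani et restriction des scalaires*, J. London Math. Soc. 59 (1999).

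[Fe] W. Feit, *Irreducible modules of $p$-solvable groups*, Proc. Sympos. Pure Math. 37 (1980).

[Ge1] M. Geck, *Character values, Schur indices and character sheaves*, Represent. Theory 7 (2003).

[Ge2] M. Geck, *On the induction of Kazhdan–Lusztig cells*, Bull. London Math. Soc. 35 (2003).

[GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.

[JZZ] F. Jiang, K. Zhang, Y. Zhou, *Blocks with a single automorphism orbit of irreducible Brauer characters*, arXiv:2604.09161.

[KLTY] S. Koshitani, C. Lassueur, İ. Tuvay, D. Yılmaz, *Maximal defect 2-blocks with dihedral defect groups up to splendid Morita equivalence*, arXiv:2611.22560.

[KM] R. Kessar, G. Malle, *Lusztig induction and $\ell$-blocks of finite reductive groups*, Pacific J. Math. 279 (2015).

[La] P. Landrock, *The non-principal 2-blocks of sporadic simple groups*, Comm. Algebra 6 (1978).

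[Li] M. Linckelmann, *The Block Theory of Finite Group Algebras II*, Cambridge, 2018.

[Lu1] G. Lusztig, *Characters of Reductive Groups over a Finite Field*, Princeton, 1984.

[Lu2] G. Lusztig, *Hecke Algebras with Unequal Parameters*, Amer. Math. Soc., 2003.

[Ma] G. Malle, *Die unipotenten Charaktere von ${}^2F_4(q^2)$*, Comm. Algebra 18 (1990).

[MNS] G. Malle, G. Navarro, B. Späth, *On blocks with one modular character*, Forum Math. 30 (2018).

[Mz] N. Mazza, *Endo-permutation modules as sources of simple modules*, J. Group Theory 6 (2003).

[OA] OpenAI, *Donovan's conjecture over algebraically closed fields* and *Integral Donovan finiteness over Witt vectors*, preprints, September 2026.

[P1] L. Puig, *Nilpotent blocks and their source algebras*, Invent. Math. 93 (1988).

[P2] L. Puig, *Affirmative answer to a question of Feit*, J. Algebra 131 (1990).

[P3] L. Puig, *Nilpotent extensions of blocks*, Math. Z. 269 (2011).

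[Ri] J. Rickard, *Finite group actions and étale cohomology*, Publ. Math. IHÉS 80 (1994).

[Ru] L. Ruhstorfer, *Jordan decomposition for the Alperin–McKay conjecture*, Adv. Math. 394 (2022).

[S1] A. Salminen, *On the sources of simple modules in nilpotent blocks*, J. Algebra 319 (2008).

[S2] A. Salminen, *Endo-permutation modules arising from the action of a $p$-group on a defect zero block*, J. Group Theory 12 (2009).

[Th] J. Thévenaz, *Endo-permutation modules, a guided tour*, in *Group Representation Theory*, EPFL Press, 2007.

[Wa] H. N. Ward, *On Ree's series of simple groups*, Trans. Amer. Math. Soc. 121 (1966).

[ZZ] K. Zhang, Y. Zhou, *Blocks with one simple module and solvable groups*, arXiv:2611.29140.
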